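\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cy}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[theorem]{Remark}

\numberwithin{equation}{section}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title{Higman embeddings with two relations and the word problem in groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every finitely generated, recursively presented group is a subgroup of a group with two generators and two defining relations,
$\la s,t\mid s^{-1}t^2s=t^3,\ R=1\ra$. In particular there is a two-relator group with undecidable word problem, and its Dehn function and space function have no recursive upper bound. It also follows that triviality is undecidable for presentations with three generators and four relators, and that no algorithm recognizes $S^2\times S^2$ up to homeomorphism.
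\end{abstract}

\section{Introduction}\label{intro}

Consider a group given by a finite presentation. A word representing the identity can be converted to the empty word by inserting and deleting relators and pairs of mutually inverse letters. For words of length at most $n$, the \emph{Dehn function} bounds the number of relators one has to use, and the \emph{space function} (or filling length) bounds the length of the intermediate words. If either function has a recursive upper bound, then the word problem is decidable.

By Higman's theorem \cite{H}, a finitely generated group embeds in a finitely presented one exactly when it is recursively presented. Later versions of this theorem make the embedding economical. The Dehn function of the larger semigroup or group can be bounded in terms of the time needed to solve the word problem in the smaller one (\cite{Bir}, \cite{BORS}). Olshanskii did the same for space, first for groups \cite{O1}, with a slightly larger set of elementary moves, and then for semigroups \cite{O2}. In these constructions the commands of a machine are turned into defining relations, so the number of relations grows with the machine.

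Here we ask how many relations are really necessary. One is not enough, since Magnus \cite{Mag} solved the word problem for all one-relator groups. Matiyasevich \cite{Mat} constructed a semigroup with three relations and undecidable word problem, and Borisov \cite{Bor} derived from it a group with twelve relators and the same property. Boone and Collins \cite{BC} and Valiev \cite{V} showed that a bounded number of relators (26 and 21, respectively) suffices to embed every finitely presented group. Borisov's bound stood for more than fifty years (see \cite{NB}); for recent work on small undecidable groups, again starting from Matiyasevich's semigroup, see Kegel, Li and Ren \cite{KLR}. Whether the word problem can be undecidable with just two relators is a well-known question \cite[Problem 9.29]{Kou}. We show that two relators are enough for the whole of Higman's theorem.

\begin{theorem}\label{main}
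For every finitely generated, recursively presented group $\Gamma$ there is a word $R$ in $s^{\pm1},t^{\pm1}$ such that $\Gamma$ is isomorphic to a subgroup of
\begin{equation}\label{G}
G=\la s,t\mid s^{-1}t^2s=t^3,\ R=1\ra .
\end{equation}
\end{theorem}

\begin{rk}
By Magnus' theorem, neither the number of relations nor the number of generators can be decreased. The first relation does not depend on $\Gamma$, so $G$ is always the quotient of the Baumslag--Solitar group $BS(2,3)$ by the normal closure of one element.
\end{rk}

\begin{cy}\label{wp}
There is a group of the form (\ref{G}) with undecidable word problem. Neither its Dehn function nor its space function is bounded by a recursive function.
\end{cy}

\begin{cy}\label{univ}
There is a group of the form (\ref{G}) whose finitely generated subgroups are, up to isomorphism, exactly the finitely generated, recursively presented groups.
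\end{cy}

The presentation (\ref{G}) is balanced: it has as many relators as generators. This gives a form of the Adian--Rabin theorem with only one relator in excess.

\begin{cy}\label{triv}
No algorithm decides whether a presentation with three generators and four relators defines the trivial group.
\end{cy}

Markov \cite{Mar} proved that the connected sum of sufficiently many copies of $S^2\times S^2$ cannot be recognized algorithmically. The number of copies has been lowered several times by means of Freedman's theorem and smaller presentations; see \cite{Go}, \cite{T}, \cite{KLR}. The same argument now shows that one copy is enough.

\begin{cy}\label{four}
No algorithm decides whether a given closed triangulated $4$-manifold is homeomorphic to $S^2\times S^2$.
\end{cy}

\begin{rk}
Unlike the theorems of \cite{BORS}, \cite{O1} and \cite{O2}, Theorem \ref{main} gives no upper bound for the Dehn function or the space function of $G$. We do not know whether our $G$ can be chosen with decidable word problem whenever $\Gamma$ has one. We also do not settle the triviality problem for balanced presentations or the recognition problem for $S^4$.
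\end{rk}

Apart from quoting Higman's theorem, the proof uses no machines. The word $R$ is a product $u_0u_1^{s}\cdots u_k^{s^k}$ in which each $u_m$ commutes with $t^6$. Put $t_m=s^{-m}ts^m$. Everything to the left of the $m$-th factor commutes with $t_m^{2^N}$, and everything to its right commutes with $t_m^{3^N}$, for large $N$. So the single relation $R=1$ implies a separate commutation relation for every factor (Section \ref{cut}). These relations have a special form, but they are enough to make many copies of one subgroup commute. The factor $u_0$ then carries all relators of the given group, one in each copy (Section \ref{end}). To see that nothing collapses, we construct representations of $BS(2,3)$ in which every factor of $R$ is trivial by itself (Section \ref{rep}).

The idea of packing many relations into one long relation is Matiyasevich's \cite{Mat}, although his mechanism for unpacking them is different. Coprime exponents were used to merge two group relators into one by Hog, Lustig and Metzler \cite{HLM}; see also \cite{BT}. Lemma \ref{words} is a variant of the usual small cancellation proof that free products are SQ-universal \cite[Chapter V]{LS}, and the wreath product in Lemma \ref{model} is used in the manner of B.\,H.~Neumann and H.~Neumann \cite{NN}.

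\section{Consequences of one long relator}\label{cut}

\subsection{Definitions}

We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}y^{-1}xy$. Permutations act on the right. Throughout the paper,
$$B=\la s,t\mid s^{-1}t^2s=t^3\ra,\qquad t_i=t^{s^i}\ \ (i\in\Z),\qquad V=\la t_{-1},t_0,t_1\ra\le B .$$
Thus $t_0=t$, and $t_{i+1}^2=t_i^3$ for all $i$.

\begin{lemma}\label{powers}
(a) The element $t^2$ centralizes $\la t_{-1},t_0\ra$, the element $t^3$ centralizes $\la t_0,t_1\ra$, and $t^6$ centralizes $V$.

(b) Let $0\le j,m\le k<N$. If $j<m$, then $t_m^{2^N}\in\la t_j^6\ra$. If $j>m$, then $t_m^{3^N}\in\la t_j^6\ra$.
\end{lemma}

\begin{proof}
Part (a) follows from $t^2=t_{-1}^3$ and $t^3=t_1^2$. By induction, $t_{i+l}^{2^l}=t_i^{3^l}$ for all $l\ge 0$. Let $l=|m-j|$, so that $1\le l<N$. If $j<m$, then $t_m^{2^N}=t_j^{3^l2^{N-l}}$. If $j>m$, then $t_m^{3^N}=t_j^{2^l3^{N-l}}$. Both exponents are divisible by $6$.
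\end{proof}

\subsection{Separating the factors}

\begin{lemma}\label{extract}
Let $v_0,\dots,v_k\in V$, and let $G$ be the quotient of $B$ by the relation
$$v_0\,v_1^{s}\,v_2^{s^2}\cdots v_k^{s^k}=1 .$$
Then the following hold in $G$:

(a) $(t^2)^{v_m}$ commutes with $t^3$ for every $m=0,\dots,k$;

(b) $v_0$ commutes with $t^3$.
\end{lemma}

\begin{proof}
Fix $m$ and write the relation as $PvS=1$. Here $v=v_m^{s^m}$, and $P$ and $S$ are the products of the factors with $j<m$ and with $j>m$, respectively. By Lemma \ref{powers}~(a), the $j$-th factor commutes with $t_j^6$. Choose an odd number $N>k$ and put
$$g=t_m^{2^N},\qquad g'=t_m^{3^N}.$$
By Lemma \ref{powers}~(b), $P$ commutes with $g$ and $S$ commutes with $g'$. Since $v=P^{-1}S^{-1}$ in $G$, we have
$$g^v=SP\,g\,P^{-1}S^{-1}=SgS^{-1}.$$
Both $S$ and $g$ commute with $g'$, and so $g^v$ commutes with $g'$.

Now $2^N\equiv2$ and $3^N\equiv 3\pmod 6$, and $t_m^6$ commutes with $t_m$ and with $v$. Hence $(t_m^2)^v$ commutes with $t_m^3$. Conjugating by $s^{-m}$ we obtain (a).

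If $m=0$, then $P=1$ and $v_0=S^{-1}$ commutes with $t^{3^N}$. It also commutes with $t^6$, which gives (b).
\end{proof}

\section{Representations of the group $B$}\label{rep}

\subsection{Words with prescribed values}

We use the following fact from small cancellation theory \cite[Chapter V, \S 9]{LS}. Let $\mathcal R$ be a symmetrized subset of a free product, with length measured in syllables. Suppose that $\mathcal R$ satisfies $C'(1/6)$: every $r\in\mathcal R$ has length greater than $6$, and every piece of $r$ has length less than $|r|/6$. Then the free factors embed in the quotient by the normal closure of $\mathcal R$.

\begin{lemma}\label{words}
For every $\ell\ge1$ there are words $w_1(x,y),\dots,w_\ell(x,y)$, with exponent sum zero in $x$ and in $y$, that have the following property. Let $D_1,D_2$ be groups, let $x_0\in D_1$ have order $3$, let $y_0\in D_2$ have order $2$, and let $d_1,\dots,d_\ell\in D_1\cup D_2$. Then $D_1$ and $D_2$ embed in the quotient of $D_1*D_2$ by the relations
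$$w_j(x_0,y_0)=d_j\qquad(j=1,\dots,\ell).$$
\end{lemma}

\begin{proof}
Choose $N\ge 10$ and pairwise distinct integers $p_{j,0},\dots,p_{j,100}$, $q_{j,1},\dots,q_{j,100}$ ($j=1,\dots,\ell$) in $[N,2N]$ such that $\sum_ip_{j,i}=\sum_iq_{j,i}$ for each $j$. For instance, for large $M$ one can take $N=100M$ and $M_j=M+101j$, let the $p_{j,i}$ be the numbers $100(M_j+e)$ with $|e|\le50$, and let the $q_{j,i}$ be the numbers $101(M_j+e)$ with $1\le|e|\le 50$. Put
$$w_j=(xy)^{p_{j,0}}\prod_{i=1}^{100}(x^{-1}y^{-1})^{q_{j,i}}(xy)^{p_{j,i}} .$$
The exponent sums are zero. We call the $201$ displayed powers the \emph{runs} of $w_j$, and all of them except the first and the last are \emph{inner}. Each run has between $2N$ and $4N$ syllables.

Substitute $x_0,y_0$ for $x,y$, and recall that $y_0^{-1}=y_0$. Let $r_j$ be the cyclically reduced form of $w_j(x_0,y_0)d_j^{-1}$, regarded as a cyclic word. The element $d_j^{-1}$ merges either with the last syllable $y_0$ or with the first syllable $x_0$. If this syllable disappears, the reduction stops as soon as two syllables $x_0$ meet, because $x_0^2\ne1$. Thus $r_j$ is obtained from the cyclic word $w_j(x_0,y_0)$ by replacing at most five consecutive syllables, at the junction of the last and the first run, by one syllable. In particular $|r_j|\ge 402N-4$.

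A \emph{block} of type $(e,\varepsilon)$, where $e\ge1$ and $\varepsilon=\pm1$, is a subword
$$x_0^{-\varepsilon}y_0\,(x_0^{\varepsilon}y_0)^e\,x_0^{-\varepsilon}.$$
Each inner run gives a block of $r_j$ and a block of $r_j^{-1}$, with the same $e$ and opposite signs. We call these blocks inner. Besides them, each cyclic word $r_j^{\pm1}$ has at most three blocks, which come from the first run, the last run and the junction. The lengths of the runs are all distinct. Hence the type of an inner block determines which of the words $r_j^{\pm1}$ it lies in, and its position there.

Suppose that a word of $50N$ syllables occurs in two of these cyclic words, or twice in one of them. In the first occurrence, at most $8N$ of its syllables belong to non-inner runs, and at most $8N+4$ belong to inner runs whose blocks are cut by its ends. So it contains at least seven complete inner blocks. At least one of them is inner in the second occurrence as well, and therefore the two occurrences coincide.

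It follows that a piece of the symmetrized set generated by $r_1,\dots,r_\ell$ has at most $50N+2$ syllables. Since $6(50N+2)<402N-4$, condition $C'(1/6)$ holds.
\end{proof}

\subsection{From permutations to quotients of $B$}\label{perm}

Fix a countable set $\Omega$ which is the disjoint union of three infinite sets $\Omega_\alpha,\Omega_\beta,\Omega_0$. Let $\alpha$ be a permutation of order $2$ with support $\Omega_\alpha$, and let $\beta$ be a permutation of order $3$ with support $\Omega_\beta$. The permutation $\tau=\alpha\beta^{-1}$ satisfies
$$\tau^3=\alpha,\qquad \tau^2=\beta .$$
Let $\mathcal A$ and $\mathcal B$ be the pointwise stabilizers in $\Sym(\Omega)$ of $\Omega_\beta$ and of $\Omega_\alpha$, respectively. Then $\alpha\in\mathcal A$, $\beta\in\mathcal B$, and
$$\la\mathcal A,\beta\ra=\mathcal A\times\la\beta\ra,\qquad \la\mathcal B,\alpha\ra=\mathcal B\times\la\alpha\ra .$$

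Let $F$ be a free group whose basis consists of $t$ and further letters $f_1,\dots,f_\ell$, each of which is declared to be an \emph{$a$-letter} or a \emph{$b$-letter}. Let $F_0\le F$ be the subgroup of words with exponent sum zero in $t$. A homomorphism $\varphi\colon F\to\Sym(\Omega)$ is \emph{admissible} if it sends $t$ to $\tau$, the $a$-letters into $\mathcal A$, and the $b$-letters into $\mathcal B$.

Using the words of Lemma \ref{words}, we define a homomorphism $\iota\colon F\to V$ by $\iota(t)=t$ and
$$\iota(f_j)=\begin{cases} w_j(t_{-1},t_0)&\text{if $f_j$ is an $a$-letter,}\\ w_j(t_0,t_1)&\text{if $f_j$ is a $b$-letter.}\end{cases}$$
By Lemma \ref{powers}~(a),
\begin{equation}\label{free}
[\iota(a),t^2]=1,\qquad[\iota(b),t^3]=1
\end{equation}
for all $a$-letters $a$ and all $b$-letters $b$.

\begin{lemma}\label{model}
For every admissible $\varphi$ there is a homomorphism $\psi$ from $B$ to some group such that, for all $f\in F_0$,
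$$\psi(\iota(f))=1\iff\varphi(f)=1 .$$
\end{lemma}

\begin{proof}
We first construct a group $W\ge\Sym(\Omega)$ and elements $\tau_i\in W$ ($i\in\Z$) such that $\tau_0=\tau$ and

\smallskip
(i) $\tau_{i+1}^2=\tau_i^3$ for all $i$;

(ii) $w_j(\tau_0,\tau_1)$ equals $\varphi(f_j)$ if $f_j$ is a $b$-letter, and equals $1$ otherwise;

(iii) $w_j(\tau_{-1},\tau_0)$ equals $\varphi(f_j)$ if $f_j$ is an $a$-letter, and equals $1$ otherwise;

(iv) $\tau_i$ and $\tau_{i+1}$ commute if $i\ge1$ or $i\le-2$.
\smallskip

Apply Lemma \ref{words} with $D_1=\mathcal B$, $x_0=\beta^{-1}$, a group $D_2=\la y_0\ra$ of order $2$, and the values $d_j$ listed in (ii). Let $Q\ge\mathcal B$ be the resulting group, and let $\la\zeta\ra$ be cyclic of order $4$. Amalgamate $\Sym(\Omega)$ with $Q\times\la\zeta\ra$ by identifying $\mathcal B\times\la\alpha\ra$ with $\mathcal B\times\la\zeta^2\ra$. Then $\tau_0=\beta^{-1}\zeta^2$. The element $\tau_1=y_0\zeta$ has order $4$, and $\tau_1^2=\alpha=\tau_0^3$. The words $w_j$ have zero exponent sums, so $w_j(\tau_0,\tau_1)=w_j(\beta^{-1},y_0)=d_j$. This is (ii).

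Apply Lemma \ref{words} again, now with a group $D_1=\la x_0\ra$ of order $3$, with $D_2=\mathcal A$, $y_0=\alpha$, and the values listed in (iii). Let $Q'\ge\mathcal A$ be the resulting group, and let $\la\xi\ra$ be cyclic of order $9$. Attach $Q'\times\la\xi\ra$ by identifying $\mathcal A\times\la\beta\ra$ with $\mathcal A\times\la\xi^3\ra$. Then $\tau_0=\alpha\xi^{-3}$. The element $\tau_{-1}=x_0\xi$ has order $9$, and $\tau_{-1}^3=\beta=\tau_0^2$. Property (iii) follows as before.

Finally, attach the quasicyclic group $\Z(2^\infty)$ along $\la\tau_1\ra$ and the quasicyclic group $\Z(3^\infty)$ along $\la\tau_{-1}\ra$. These groups are abelian and divisible. So we can choose $\tau_2,\tau_3,\dots$ in the first and $\tau_{-2},\tau_{-3},\dots$ in the second so that (i) and (iv) hold. The resulting tree product is $W$.

Now take the unrestricted wreath product $W^{\Z}\rtimes\la\sigma\ra$, where $\theta^{\sigma}(i)=\theta(i+1)$ for $\theta\in W^\Z$. By (i), the formulas
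$$\psi(t)=(\tau_i)_{i\in\Z},\qquad\psi(s)=\sigma$$
define a homomorphism of $B$. For $f\in F$, the element $\psi(\iota(f))$ lies in $W^\Z$. Its $i$-th coordinate is the value of $f$ under the substitution that sends $t$ to $\tau_i$, an $a$-letter $f_j$ to $w_j(\tau_{i-1},\tau_i)$, and a $b$-letter $f_j$ to $w_j(\tau_i,\tau_{i+1})$.

For $i=0$ this substitution is $\varphi$, by (ii) and (iii). For $i\ne0$ it sends every $f_j$ to $1$. Indeed, each $w_j$ vanishes on a commuting pair; the only pairs not covered by (iv) are $(\tau_0,\tau_1)$, for the $a$-letters when $i=1$, and $(\tau_{-1},\tau_0)$, for the $b$-letters when $i=-1$, and there (ii) and (iii) apply. Thus for $f\in F_0$ the coordinate with index $0$ is $\varphi(f)$ and all other coordinates are trivial.
\end{proof}

\section{The relator $R$ and completion of proofs}\label{end}

\subsection{Construction of the relator}\label{constr}

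In this subsection and the next one we fix a finitely presented group
$$\Pi=\la\gamma_1,\dots,\gamma_r\mid\rho_1,\dots,\rho_n\ra\qquad(r,n\ge1)$$
in which every generator $\gamma_j$ has infinite order. We choose the basis of $F$ and an admissible homomorphism $\varphi$ at the same time.

For each $j$, amalgamate $\Pi$ with a copy $\la\alpha_j,\beta_j\mid\alpha_j^2,\beta_j^3\ra$ of the modular group, identifying $\gamma_j$ with the element $[\alpha_j,\beta_j]$ of infinite order. We obtain a countably infinite group $\Lambda\ge\Pi$. Choose an infinite set $\Delta\subset\Omega_0$ and identify it with $\Lambda$. Let $\Lambda$ act on $\Delta$ by right multiplication and fix all other points. From now on $\Lambda\le\Sym(\Omega)$, and all $\alpha_j$ and $\beta_j$ have support $\Delta$. Choose also infinite sets $\Delta_1,\dots,\Delta_n\subset\Omega_\alpha$ such that the $2n$ sets $\Delta_i$, $\Delta_i\alpha$ are pairwise disjoint.

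On the set $\Omega\setminus\Omega_\beta$, both $\alpha$ and $\alpha_j$ have infinitely many cycles of length $2$ and infinitely many fixed points. So they are conjugate in $\mathcal A$. In the same way $\beta$ and $\beta_j$ are conjugate in $\mathcal B$. The sets $\Delta$ and $\Delta_i$ are infinite and have infinite complements in $\Omega\setminus\Omega_\beta$. Hence we can introduce $a$-letters $a_1,\dots,a_r,c_1,\dots,c_n$ and $b$-letters $b_1,\dots,b_r$ and give them admissible values such that
$$\alpha^{\varphi(a_j)}=\alpha_j,\qquad\beta^{\varphi(b_j)}=\beta_j,\qquad\Delta\varphi(c_i)=\Delta_i .$$
Define the words
$$X_j=(t^3)^{a_j},\qquad Y_j=(t^2)^{b_j},\qquad h_j=[X_j,Y_j]$$
and the finite sets
$$\mathcal X=\{X_j,\,X_j^{Y_j}: j\le r\},\qquad\mathcal Y=\{Y_j,\,Y_j^{X_j}: j\le r\},\qquad\mathcal C=\{c_i,\,c_it^3: i\le n\}.$$
Then $h_j\in F_0$ and $\varphi(h_j)=\gamma_j$. Also
\begin{equation}\label{both}
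h_j=X_j^{-1}X_j^{Y_j}=(Y_j^{X_j})^{-1}Y_j\in\la\mathcal X\ra\cap\la\mathcal Y\ra .
\end{equation}
The sets $\Delta\varphi(c)$, $c\in\mathcal C$, are pairwise disjoint subsets of $\Omega_\alpha$.

Enumerate by $m=1,\dots,k$ all quadruples $(X,Y,c,c')$ with $X\in\mathcal X$, $Y\in\mathcal Y$, $c,c'\in\mathcal C$ and $c\ne c'$. For the $m$-th quadruple write
\begin{equation}\label{conj}
X^c=(t^3)^{g_m},\qquad Y^{c'}=(t^2)^{g'_m}.
\end{equation}
Multiplying $g_m$ and $g'_m$ on the left by powers of $t$, we may assume that they lie in $F_0$.

\begin{lemma}\label{coset}
The permutation $\varphi(g'_mg_m^{-1})$ belongs to the product $\mathcal A\mathcal B$.
\end{lemma}

\begin{proof}
Denote this permutation by $\pi$. Comparing supports in (\ref{conj}), we get
$$\Omega_\alpha\varphi(g_m)=\Delta\varphi(c),\qquad\Omega_\beta\varphi(g'_m)=\Delta\varphi(c').$$
These two sets are disjoint, and their union misses the infinite set $\Omega_0$. Apply $\varphi(g_m)^{-1}$ to them. We see that $\Omega_\beta\pi$ lies in $\Omega\setminus\Omega_\alpha$ and has infinite complement there. The same is true of $\Omega_\beta$. So the restriction of $\pi$ to $\Omega_\beta$ extends to a permutation $\pi_1\in\mathcal B$. Then $\pi\pi_1^{-1}$ fixes $\Omega_\beta$ pointwise, that is, $\pi\pi_1^{-1}\in\mathcal A$.
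\end{proof}

For each $m$ introduce one more $a$-letter $a'_m$ and one more $b$-letter $b'_m$. By Lemma \ref{coset} we can give them admissible values with $\varphi(a'_m)\varphi(b'_m)=\varphi(g'_mg_m^{-1})$. This completes the choice of $F$ and $\varphi$, and so determines the homomorphism $\iota$ of Subsection \ref{perm}.

Let $\rho_i(h)$ be the result of substituting $h_1,\dots,h_r$ for $\gamma_1,\dots,\gamma_r$ in $\rho_i$. Put
\begin{equation}\label{u}
u_0=\rho_1(h)^{c_1}\cdots\rho_n(h)^{c_n},\qquad u_m=(a'_m)^{-1}g'_mg_m^{-1}(b'_m)^{-1}\quad(1\le m\le k).
\end{equation}
All these words lie in $F_0$, and $\varphi(u_m)=1$ for $m=0,\dots,k$. Finally, let
\begin{equation}\label{R}
R=\iota(u_0)\,\iota(u_1)^{s}\,\iota(u_2)^{s^2}\cdots\iota(u_k)^{s^k},
\end{equation}
and let $G$ be the group (\ref{G}) with this relator.

\begin{rk}
The word $R$ can be written down directly from the presentation of $\Pi$. The permutations are needed only for the proof of Lemma \ref{onto}.
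\end{rk}

\subsection{A central extension of $\Pi$ inside $G$}

For $f\in F$ we denote by $\bar f$ the image of $\iota(f)$ in $G$. Let
$$K=\la\bar h_1,\dots,\bar h_r\ra\le G .$$

\begin{lemma}\label{onto}
The map $\bar h_j\mapsto\gamma_j$ extends to an epimorphism $K\to\Pi$.
\end{lemma}

\begin{proof}
Take the homomorphism $\psi$ given by Lemma \ref{model} for our $\varphi$. Every $u_m$ lies in $F_0\cap\ker\varphi$, so $\psi$ sends every factor of (\ref{R}) to $1$. Hence $\psi$ factors through $G$.

Let $f$ be a word in $h_1,\dots,h_r$ with $\bar f=1$. Then $\psi(\iota(f))=1$. Since $f\in F_0$, it follows that $\varphi(f)=1$. As $\varphi(h_j)=\gamma_j$, the same word in $\gamma_1,\dots,\gamma_r$ is trivial in $\Pi$.
\end{proof}

For $c\in\mathcal C$, let $P_c$ and $Q_c$ be the images in $G$ of the subgroups $\la\mathcal X\ra^c$ and $\la\mathcal Y\ra^c$ of $F$.

\begin{lemma}\label{commute}
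If $c\ne c'$, then $P_c$ centralizes $Q_{c'}$.
\end{lemma}

\begin{proof}
Let $(X,Y,c,c')$ be the $m$-th quadruple. By Lemma \ref{extract}~(a), the element $(t^2)^{\bar u_m}$ commutes with $t^3$ in $G$. Conjugate both elements by $\bar b'_m\bar g_m$. By (\ref{u}), they become
$$(t^2)^{(\bar a'_m)^{-1}\bar g'_m}\qquad\text{and}\qquad(t^3)^{\bar b'_m\bar g_m}.$$
By (\ref{free}), these are $(t^2)^{\bar g'_m}$ and $(t^3)^{\bar g_m}$. By (\ref{conj}), they are the images of $Y^{c'}$ and $X^c$. So every generator of $P_c$ commutes with every generator of $Q_{c'}$.
\end{proof}

\begin{lemma}\label{central}
The kernel of the epimorphism $K\to\Pi$ is central in $K$.
\end{lemma}

\begin{proof}
The kernel is the normal closure in $K$ of the images $z_i$ of the words $\rho_i(h)$. So it suffices to show that each $z_l$ is central in $K$. By (\ref{both}),
$$K^{\bar c}\le P_c\cap Q_c\qquad\text{for all }c\in\mathcal C .$$
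By Lemma \ref{extract}~(b), $\bar u_0$ commutes with $t^3$. This gives two expressions for it:
$$\bar u_0=z_1^{\bar c_1}\cdots z_n^{\bar c_n}=z_1^{\bar c_1t^3}\cdots z_n^{\bar c_nt^3}.$$

The $i$-th factor of the second product lies in $Q_{c_it^3}$, and $c_it^3\ne c_l$. By Lemma \ref{commute}, the subgroup $P_{c_l}$ centralizes all these factors, and hence it centralizes $\bar u_0$. By the same lemma it centralizes the factors $z_i^{\bar c_i}\in Q_{c_i}$ of the first product with $i\ne l$. Therefore it centralizes the remaining factor $z_l^{\bar c_l}$. Since $K^{\bar c_l}\le P_{c_l}$, the element $z_l$ is central in $K$.
\end{proof}

\subsection{Completion of proofs}

{\bf Proof of Theorem \ref{main}.} By Higman's theorem \cite{H}, $\Gamma$ embeds in a finitely presented group. By a theorem of Baumslag, Dyer and Miller \cite{BDM}, every finitely presented group embeds in a finitely presented acyclic group. So we have $\Gamma\le\Gamma_1$, where $\Gamma_1$ is finitely presented and $H_1(\Gamma_1,\Z)=H_2(\Gamma_1,\Z)=0$.

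Let $\Pi=\Gamma_1*\la z\ra$, where $z$ has infinite order. This group is generated by $z$ and the products $z\gamma$, where $\gamma$ runs over a finite generating set of $\Gamma_1$. All these generators have infinite order. Hence Subsection \ref{constr} applies and produces a group $G$ of the form (\ref{G}).

By Lemmas \ref{onto} and \ref{central}, the subgroup $K\le G$ is a central extension of $\Pi$. The preimage of $\Gamma_1$ in $K$ is then a central extension of $\Gamma_1$ by an abelian group $Z$. The universal coefficient theorem gives $H^2(\Gamma_1,Z)=0$, so this extension splits. Thus $\Gamma_1$, and with it $\Gamma$, embeds in $G$. $\Box$

\medskip
{\bf Proof of Corollary \ref{wp}.} Apply Theorem \ref{main} to a finitely presented group with undecidable word problem, which exists by the Novikov--Boone theorem. Decidability of the word problem passes to finitely generated subgroups, so the word problem of $G$ is undecidable. A recursive bound on the Dehn function or on the space function would let one solve it by a finite search. $\Box$

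\medskip
{\bf Proof of Corollary \ref{univ}.} Higman \cite{H} showed that some finitely presented group contains all finitely generated, recursively presented groups. Apply Theorem \ref{main} to it. Conversely, every finitely generated subgroup of a finitely presented group is recursively presented. $\Box$

\medskip
{\bf Proof of Corollary \ref{triv}.} Let $G$ be the group from Corollary \ref{wp}. Note that the relation $s=1$ implies $t=1$, and so $s\ne1$ in $G$. Given a word $w$ in $s^{\pm1},t^{\pm1}$, let $G_w$ be the quotient of $G*\la z\ra$ by the two relators
$$r_1=wz\,wz^2\cdots wz^{10}\,wz^{-54},\qquad r_2=sz^{11}\,wz^{12}\,wz^{13}\cdots wz^{21}.$$
This presentation of $G_w$ has three generators and four relators.

If $w=1$ in $G$, then $r_1=z$. So $z=1$ in $G_w$, then $s=1$ by the relator $r_2$, and $G_w$ is trivial.

If $w\ne1$ in $G$, then $r_1$ and $r_2$ are cyclically reduced words of $22$ syllables in the free product. The exponents of $z$ in them have pairwise different absolute values. Hence a piece cannot have a power of $z$ among its interior syllables, and so it has at most $3<22/6$ syllables. Condition $C'(1/6)$ holds, $G$ embeds in $G_w$, and $G_w$ is nontrivial.

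Thus an algorithm for triviality would solve the word problem in $G$. $\Box$

\medskip
{\bf Proof of Corollary \ref{four}.} We follow Markov's construction (\cite{Mar}, see also \cite{Go}). The presentation complex of $G_w$ has Euler characteristic $1-3+4=2$. One can effectively embed it in $\mathbb R^5$ and triangulate the boundary $N_w$ of a regular neighborhood. Then $N_w$ is a closed piecewise linear, hence smoothable, $4$-manifold with $\pi_1(N_w)\cong G_w$ and Euler characteristic $4$. It bounds a region in $\mathbb R^5$, so it is spin and has signature zero.

If $G_w$ is trivial, then the intersection form of $N_w$ is even and unimodular, of rank $2$ and signature $0$. So it is the hyperbolic form, and $N_w$ is homeomorphic to $S^2\times S^2$ by Freedman's theorem \cite{F}. If $G_w$ is nontrivial, then $N_w$ is not simply connected. Hence $N_w$ is homeomorphic to $S^2\times S^2$ if and only if $w=1$ in $G$, and this is undecidable. $\Box$

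\end{document}
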